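\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}

\title{Classification of Low Codimension Actions of $\SL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G=\SL(n,\R)$, $n\ge3$, act smoothly and locally freely on a closed connected manifold, with orbits of codimension at most $n-2$. We show that the action has a finite equivariant cover $G/\Gamma\times N$, where $\Gamma$ is a cocompact lattice and the action on $N$ is trivial. The bound $n-2$ is sharp. The main step is to prove that every probability measure invariant under the upper triangular group is $G$-invariant.

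For actions induced from a cocompact lattice, this is the case of Zimmer's conjecture proved by Brown, Fisher and Hurtado. Here the lattice is part of the conclusion.
\end{abstract}
\maketitle

\section{Introduction}

The Zimmer program \cite{Zim87} predicts that higher rank simple Lie groups and their lattices act only in trivial ways on manifolds that are too small. Brown, Fisher and Hurtado \cite{BFH} proved that a smooth action of a cocompact lattice of $\SL(n,\R)$, $n\ge3$, on a closed manifold of dimension at most $n-2$ has finite image; see \cite{ABZ,LM} for later progress on lattices. Their proof takes place on the induced space, where the Lie group acts \emph{locally freely}, that is, with discrete stabilizers. We show that the same rigidity holds for every locally free action. Throughout, smooth means $C^\infty$.

\begin{theorem}\label{main}
Let $G=\SL(n,\R)$, $n\ge3$, act smoothly and locally freely on a closed connected manifold $M$ with $\dim M\le\dim G+n-2$. Then there are a cocompact lattice $\Gamma\le G$, a closed manifold $N$, and a smooth, finite, $G$-equivariant covering $G/\Gamma\times N\to M$, where $G$ acts trivially on $N$.
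\end{theorem}

Most of the paper is devoted to the following statement, from which we deduce Theorem \ref{main}. Let $P\le G$ be the group of upper triangular matrices with positive diagonal.

\begin{theorem}\label{measure}
Under the hypotheses of Theorem \ref{main}, every $P$-invariant probability measure on $M$ is $G$-invariant. In particular, $G$ preserves a probability measure.
\end{theorem}

The closest earlier result is due to Arosemena Serrato \cite{AS}, who treats codimension one by producing an invariant measure and applying a theorem of Stuck and Zimmer \cite{SZ}. That paper asks whether locally free actions on manifolds of small dimension always preserve a probability measure. Theorem \ref{measure} answers this for $\SL(n,\R)$ in the optimal range. The result of \cite{AS} covers all higher rank simple groups and $C^2$ actions, which ours does not. We do not use it.

For induced actions, the invariance of $P$-invariant measures is due to Brown, Rodriguez Hertz and Wang \cite{BRW22}, whose proof compares entropies with those of the factor $G/\Gamma$. Without that factor, entropy does not bound the codimension, since one strongly contracted transverse direction could balance all the roots. Nevo and Zimmer \cite{NZ} obtain a measurable projective factor from a non-invariant stationary measure, again with no bound on the codimension. The obstruction that we find is arithmetic: the transversal has to contain a Galois conjugate of the unipotent radical of a parabolic subgroup. Under the assumption of a transverse Lie structure, foliations with locally symmetric leaves were studied by Zimmer \cite{Zim88} and by Meigniez and Nozawa \cite{MN}.

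\subsection{Outline of the proof}

Theorem \ref{measure} is proved by contradiction. As in \cite{AS}, we fix a $P$-invariant measure that is not $G$-invariant and study its Lyapunov exponents transverse to the orbits. Some diagonal one-parameter subgroup kills all of them. In Section \ref{stab} this singles out a proper parabolic subgroup $Q=LV$.

We follow elements of $G$ of size $e^{Ct}$, with $t\to\infty$, and ignore errors smaller than every power of $e^{-t}$. This turns the smooth action into an analytic action over a non-archimedean field $K$. In Section \ref{sheets} an entropy count places a positive part of the measure on analytic \emph{sheets}, which meet the $G$-orbits along $Q$-orbits. Returns of $V$-orbits to a sheet define deck transformations of it.

In Section \ref{bieb} we show that these transformations span a nilpotent Lie algebra defined over a proper subfield $k\subset K$. The argument uses the shrinking commutators of Bieberbach and Zassenhaus; compare \cite{Car} for Riemannian foliations and \cite{BGT} for their use in ultraproducts. In Section \ref{galois} we find the Lie algebra of $V$ inside this algebra, as an ideal with no non-zero $k$-rational vector. One of its Galois conjugates is transverse to the orbits. The codimension is therefore at least $\dim V\ge n-1$.

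Section \ref{class} deduces Theorem \ref{main}. It follows the scheme of \cite{BFH}, averaging and then strong property (T), with a reduction to $P$-invariant measures as in \cite{ABZ}. We also have to construct an invariant transverse foliation, which induced actions have from the start.

\subsection{Examples}

\begin{example}
For a cocompact lattice $\Gamma$, the diagonal action on $G/\Gamma\times\R\mathrm P^{n-1}$ is locally free, has codimension $n-1$, and preserves no probability measure. So both theorems are sharp.
\end{example}

\begin{example}
Galois conjugates do occur as transversals, as in the construction of Inoue surfaces. Let $F$ be a cubic field with one real place, $\epsilon$ a unit of infinite order and norm one, and $m\ge5$. Let
\[
H=\big(\C^*\times\SO(m,\C)\times\SO(m)\big)\ltimes(\C^m\oplus\R^m),
\]
where $\lambda\in\C^*$ acts by $(\lambda,|\lambda|^{-2})$. A torsion-free subgroup $\Lambda$ of finite index in $(\langle\epsilon\rangle\times\SO(m,\mathcal O_F))\ltimes\mathcal O_F^m$ is a cocompact lattice in $H$. The parabolic subgroup $(\C^*\times\SO(m,\C))\ltimes\C^m$ of $\SO(m+2,\C)$ acts locally freely on $\SO(m)\backslash H/\Lambda$ with codimension $m$. Inducing gives a locally free action of $\SO(m+2,\C)$ of codimension $m$ with no invariant probability measure. By contrast, smooth actions of its lattices on closed $m$-manifolds are finite \cite{ABZ}. So for general groups, the critical codimension can be smaller than the critical dimension for lattices.
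\end{example}

\section{Preliminaries}

We keep the hypotheses of Theorem \ref{main} and put $d=\dim M-\dim G$.

\subsection{Transverse exponents}

Write $P=AU$, with $A=\exp\mf a$ diagonal and $U$ unipotent. The root groups are $U^\beta=\exp\R X_\beta$. We regard linear forms on $\mf a$ as functions on $A$ as well. Let $\mathcal N$ be the normal bundle of the orbit foliation and $D^\perp g$ the derivative of $g$ on $\mathcal N$.

For an $A$-invariant ergodic probability measure $\mu$, the higher rank Oseledets theorem \cite[Theorem 2.4]{BRW23} applied to $D^\perp$ gives \emph{transverse exponents} $\lambda_1,\dots,\lambda_d\in\mf a^*$. Since $d<\dim\mf a$,
\[
\mf a_0=\mf a_0(\mu):=\textstyle\bigcap_i\ker\lambda_i\ne0 .
\]
An element of the normalizer of $A$ that preserves $\mu$ preserves $\mf a_0$. By the Mautner phenomenon, almost all $A$-ergodic components of an $AU^\beta$-invariant measure are $U^\beta$-invariant.

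\subsection{Entropy}\label{entropy}

Let $\mu$ be $A$-ergodic and $\eta$ an $A$-invariant measurable partition. For $a\in A$ we have $h_\mu(a\mid\eta)=h_\mu(a^{-1}\mid\eta)$. By \cite[Theorem 13.1]{BRW23},
\begin{equation}\label{product}
h_\mu(a\mid\eta)=\sum_{\chi(a)>0}h_\mu(a\mid\mathcal W^\chi\vee\eta),
\end{equation}
where the $\mathcal W^\chi$ are the coarse Lyapunov foliations.

Call a root $\beta$ \emph{non-resonant} if no transverse exponent is a non-zero multiple of it. This holds whenever $\beta|_{\mf a_0}\neq0$. In that case $\mathcal W^\beta$ is the foliation by $U^\beta$-orbits, and its term in \eqref{product} is $\delta_\beta(\eta)\beta(a)$. Here $\delta_\beta(\eta)\in[0,1]$ is the pointwise dimension of the leafwise measures along $U^\beta$ of $\mu$ conditioned on $\eta$. For trivial $\eta$ we write $\delta_\beta$, and $\delta_\beta=1$ if and only if $\mu$ is $U^\beta$-invariant. See \cite{LY} and \cite[Section 7]{BRW23}.

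\subsection{Robinson's field}

Fix a non-principal ultrafilter on $\N$ and denote ultrapowers by a star. We use internal sets, overspill, countable saturation and Loeb measure as in \cite{Gol}. The Loeb measure on ${}^*M$ obtained from a measure $\mu$ is again written $\mu$. Constants $C,C',C_1,\dots$ are standard.

Let $t\in{}^*\N$ be the class of $(1,2,3,\dots)$ and let $\rho=e^{-t}$. Write $|\cdot|_\infty$ for the usual absolute value. A hyperreal $x$ is \emph{moderate} if $|x|_\infty\le\rho^{-C}$ for some $C$, and \emph{negligible} if $|x|_\infty\le\rho^C$ for all $C$. Robinson's field $K$ is the ring of moderate numbers modulo the negligible ones \cite{LR}. It is complete for the non-archimedean absolute value
\[
|x|=\exp\operatorname{st}\big(t^{-1}\log|x|_\infty\big).
\]
Thus $|\rho|=e^{-1}$, and non-zero real numbers have absolute value $1$. Let $\mathcal O=\{|x|\le1\}$. Let $k\subset K$ be the field of quotients of moderate hyperintegers. Then $k\ne K$, because $p^2-2q^2$ is not negligible for hyperintegers $p$ and $q\ne0$.

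Until Section \ref{class}, $\|\cdot\|$ is the maximum norm over $K$, or the corresponding supremum norm of a function. For an algebraic subgroup $H\le G$ put
\[
H^{<1}=\{h\in H(K):\|h-1\|<1\}.
\]
A function on a closed ball of $K^j$ is \emph{analytic} if it is given by one power series converging on the ball. We use the Cauchy estimates, the identity theorem and the implicit function theorem for such functions. The residue field has characteristic zero, so an analytic function on $\mathcal O^j$ that vanishes on $\mathbb Z^j$ is zero.

An internal smooth map is \emph{moderate} if, for some $C$, its derivatives of each standard order $j$ are bounded by $\rho^{-C(j+1)}$. By Taylor's formula, it induces analytic maps on balls of radius less than $e^{-C}$ in its domain. Writing $g\in G$ as a product of $O(1+\log\|g\|_\infty)$ bounded elements shows that
\begin{equation}\label{Cj}
\|g\|_{C^j(M)}\le C_j\|g\|_\infty^{\kappa j}\qquad(j\ge1)
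\end{equation}
for some constant $\kappa$. Hence $G(K)$ acts by locally analytic maps on the quotient $\mathbf M$ of ${}^*M$ by negligible distances. We use the same letter for an internal object and its image over $K$.

For $x\in M$ let $\tau_x(y)$, $y\in\R^d$, be the normal exponential map of the orbit of $x$, written in a measurably chosen orthonormal frame. For $x\in{}^*M$, the chart $(g,y)\mapsto g\tau_x(y)$ identifies $G^{<1}\times\{\|y\|<1\}$ with the open unit ball about $x$ in $\mathbf M$, for the ultrametric $|\operatorname{dist}(\cdot,\cdot)|$. Every element of $U(K)$ is conjugate into $G^{<1}$. Therefore
\begin{equation}\label{free}
U(K)\text{ acts freely on }\mathbf M .
\end{equation}

\section{The stabilizer of a $P$-invariant measure}\label{stab}

By ergodic decomposition, Theorem \ref{measure} follows once we contradict the next assumption, which stays in force until the end of Section \ref{galois}.

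\begin{assumption}\label{ass}
The measure $\mu$ is $P$-invariant and $A$-ergodic, and is not $G$-invariant.
\end{assumption}

Let $Q_0$ be the identity component of the stabilizer of $\mu$. Its Lie algebra is a proper block upper triangular subalgebra of $\mf g$.

\begin{lemma}\label{ent}
For $b\in\mf a_0$ we have $h_\mu(\exp b)=\sum_{U^\beta\le Q_0}\max(\beta(b),0)$.
\end{lemma}

\begin{proof}
By Section \ref{entropy}, it suffices to show that $\delta_{-\beta}\in\{0,1\}$ for each non-resonant positive root $\beta$. Choose $b'\in\ker\beta$ on which no exponent vanishes other than the multiples of $\beta$. Let $\eta$ be the ergodic decomposition for the flow $\exp\R b'$. By the Hopf argument, conditioning on $\eta$ does not change the terms of \eqref{product} with $\chi\ne\pm\beta$. Comparing $a$ with $a^{-1}$, with and without $\eta$, gives
\[
\delta_\beta-\delta_\beta(\eta)=\delta_{-\beta}-\delta_{-\beta}(\eta).
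\]
We know that $\delta_\beta=1$, and we show as in \cite{KS} that $\delta_{\pm\beta}(\eta)$ are integers. The flow commutes with $U^{\pm\beta}$. So the leafwise measure $\nu$ of an ergodic component along either group is almost everywhere constant up to scale. Hence $\nu$ is proportional to its translate by $u$ for $\nu$-almost every $u$. Such $u$ form a closed subgroup of $\R$, so $\nu$ is atomic or equivalent to Lebesgue measure.
\end{proof}

The space $\mf a_0$ is invariant under permutations within each diagonal block of $Q_0$. So one of the following cases holds. In each we define a subspace $\mf b\subset\mf a_0$ and a block upper triangular group $Q$.

\emph{Case I: the elements of $\mf a_0$ are scalar on each block.} Let $\mf b$ be a line in $\mf a_0$. The blocks of $Q$ are the maximal intervals of indices on which $\mf b$ is scalar.

\emph{Case II: $\mf a_0$ contains all traceless diagonal matrices supported on some block of size $m$, with $2\le m<n$.} Let $\mf b$ be the space of these matrices. To obtain $Q$, keep this block, merge the blocks before it, and merge the blocks after it.

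In both cases $Q_0\le Q\ne G$. Write $Q=LV$, with $L$ block diagonal and $V=\exp\mf v$ the unipotent radical, and let $V^-$ be the transpose of $V$. Then
\[
\dim V\ge n-1 .
\]
Call a root of $V$ \emph{basic} if it joins two consecutive blocks of $Q$. The basic root groups generate $V$, and no basic root vanishes on $\mf b$.

\section{Sheets and their holonomy}\label{sheets}

\subsection{Tame holonomy}

Let $D=\{y\in K^d:\|y\|\le e^{-1}\}$. A \emph{transition} from $x$ to $x'$ is a pair $(c,h)$, where $c:D\to G(K)$ is analytic, $h$ is an analytic isometry of $D$ with analytic inverse, and
\[
c(y)\tau_x(y)=\tau_{x'}(h(y)).
\]
Transitions compose by $(c',h')(c,h)=((c'\circ h)c,h'\circ h)$. For moderate $g$, call $(g,x)$ \emph{tame} if there is a transition from $x$ to $gx$ with $c(0)=g$ and $h(0)=0$. It is unique by the identity theorem, and we write $c=c_{g,x}$. Let $\mathcal K$ be the group of analytic maps $c:D\to G(K)$ with $\|c-1\|\le e^{-1/2}$.

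A \emph{Pesin set} is a measurable set $X\subset M$ on which $\log\|(D^\perp_x\exp b)^{\pm1}\|_\infty=o(\|b\|_\infty)$ uniformly as $b\to\infty$ in $\mf a_0$. By Egorov's theorem, there are Pesin sets of measure arbitrarily close to one. Points of the sets ${}^*X$ are \emph{Pesin points}.

\begin{lemma}\label{tame}
\begin{enumerate}
\item If $\|g\|\le1$, then $(g,x)$ is tame and $c_{g,x}\in\mathcal Kg$. If $|\operatorname{dist}(x,x')|\le e^{-1}$, there is a transition from $x$ to $x'$ with $c\in\mathcal K$.
\item If $x$ is a Pesin point and $a=\exp(tb)$ with $b\in\mf a_0$, then $(a,x)$ is tame and $c_{a,x}\in\mathcal Ka\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $g$ \emph{short} if $\|g\|^\kappa\le e^{1/4}$. For short $g$ write $g\tau_x(y)=f(y)\tau_{gx}(h(y))$. By \eqref{Cj}, the Taylor coefficients of $f$ and $h$ of degree $j\ge1$ are at most $e^{j/4}$. So $f\in\mathcal K$, and the non-linear part of $h$ has Lipschitz constant less than one on $D$. Thus $(g,x)$ is tame, with $c_{g,x}=f^{-1}g$, as soon as $D^\perp_xg\in\operatorname{GL}_d(\mathcal O)$. This gives the first claim of (1). The second follows in the same way from the change of charts.

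For (2), write $a=a_1^j$ with $a_1$ short and $j\in\N$. Each $D^\perp_xa_1^i$ lies in $\operatorname{GL}_d(\mathcal O)$, so each pair $(a_1,a_1^ix)$ is tame. Hence $c_{a,x}\in(\mathcal Ka_1)^j$. By Gaussian elimination, an element of $\mathcal K$ is a product $f^-f^+$ of elements of $\mathcal K$, where conjugation by $a_1$ does not expand $f^-$ and conjugation by $a_1^{-1}$ does not expand $f^+$. So $a_1\mathcal Ka_1^i\subset\mathcal Ka_1^{i+1}\mathcal K$, and (2) follows by induction.
\end{proof}

\subsection{Sheets}

\begin{definition}
An \emph{$\ell$-system} is an internal family $(B_i,F_i)_{i\in I}$ with the following properties. The cardinality of $I$ is moderate. The $B_i\subset{}^*M$ are balls of a common radius $\rho^C$. The maps $F_i:2B_i\to{}^*\R^\ell$ are moderate with a common constant, and are annihilated by the vector fields of $\mf q=\operatorname{Lie}Q$.

A point $x\in B_i$ is a \emph{zero} of $F_i$ if $F_i(x)=0$ in $K^\ell$. It is a \emph{regular zero} if, in addition, $d_xF_i$ has rank $\ell$ over $K$.
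\end{definition}

We subdivide the balls of a system whenever this is convenient. By saturation, the set of regular zeros of a system is a countable union of countable intersections of internal sets, so it is measurable.

From now on, $\ell\ge0$ is the largest integer for which the regular zeros of some $\ell$-system have positive measure. Choose countably many $\ell$-systems such that the union $\Omega$ of their sets of regular zeros has the largest possible measure.

\begin{lemma}\label{unique}
Let $(F_i)$ be an $\ell$-system and $(f_j)$ a $1$-system. Almost every $x$ has the following property: if $x$ is a regular zero of $F_i$ and a zero of $f_j$, then $f_j$ vanishes on the germ of $\{F_i=0\}\subset\mathbf M$ at $x$.
\end{lemma}

\begin{proof}
Use transverse coordinates from a finite atlas for the foliation by $Q$-orbits. If there are only $\ell$ of them, the germ lies in one orbit and there is nothing to prove. Otherwise, for each set $J$ of $\ell+1$ coordinates, consider the vector field
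\[
f\mapsto\det\partial(F_i,f)/\partial y_J .
\]
Near a regular zero, these fields span the tangent spaces of $\{F_i=0\}$ in the transversal.

Suppose that the analytic function $f_j$ does not vanish on the germ. Then it vanishes there to finite order. So some word in these fields, applied to $f_j$, gives a function $f'$ such that $x$ is a regular zero of $(F_i,f')$. For each of the countably many words, the maps $(F_i,f')$ form an $(\ell+1)$-system. Its regular zeros form a null set by the choice of $\ell$.
\end{proof}

After discarding a null set from $\Omega$, each $x\in\Omega$ therefore has a well defined germ $S_x=\{F_i=0\}$, the \emph{sheet} at $x$.

Consider an internal family of moderately many moderate elements $q\in{}^*Q_0$. They preserve $\mu$ and $\mf q$, and the pullbacks of a system by all of them form a single system. So each $q$ preserves $\Omega$ up to a null set. Moreover, by Lemma \ref{unique}, for almost every $x\in\Omega$,
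\begin{equation}\label{equiv}
qS_x=S_{qx}\quad\text{for all $q$ in the family with $qx\in\Omega$.}
\end{equation}

\subsection{Sheets meet $G$-orbits along $Q$-orbits}

The entropy formula of Lemma \ref{ent} produces equations for the measure.

\begin{lemma}\label{equation}
Let $\alpha=e_i-e_{i+1}$ be a simple root of $V$. There are countably many $1$-systems such that almost every $x$ is a zero of one of their functions $f$, and
\[
|d_xf(\xi\cdot x)-\xi_{i+1,i}|<\|\xi\|\qquad\text{for all }0\ne\xi\in\mf g_K .
\]
\end{lemma}

\begin{proof}
Choose $b\in\mf b$ with $\alpha(b)<0$ and $\exp(tb)$ short. Put $s=\exp b$ and $\mathsf h=h_\mu(s)$. Fix small real numbers $\eps,\delta>0$ and a Pesin set $X$ of measure greater than $1-\eps$. Let $C\in\N$ and $T=Ct$. The constants $C_1,C_2,C_3$ below do not depend on $C$.

\emph{Step 1: a covering.} By the Shannon--McMillan--Breiman theorem, there is an internal family of at most $e^{T\mathsf h}\rho^{-C_1}$ disjoint sets $\mathcal B\subset{}^*X$, of total measure greater than $1-2\eps$, with
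\[
\operatorname{diam}\mathcal B\le\rho^3,\qquad\operatorname{diam}s^j\mathcal B\le\delta\quad(0\le j\le T).
\]
Here we use that almost all $s$-ergodic components have entropy $\mathsf h$, since $\mu$ is $A$-ergodic.

Let $W$ be the ball of radius $\rho^3$ about $1$ in ${}^*Q_0$, with normalized Haar measure $\nu$. Suppose $q_1,q_2\in W$ and $q_1^{-1}x,q_2^{-1}x\in\mathcal B$. By local freeness and induction on $j$, the element $s^jq_1^{-1}q_2s^{-j}$ stays $O(\delta)$-close to $1$ for $j\le T$. By Lemma \ref{ent}, it follows that $\nu\{q:q^{-1}x\in\mathcal B\}\le e^{-T\mathsf h}\rho^{-C_2}$. So every internal set $Y$ of measure at least $3\eps$ satisfies
\[
\eps\le\sum_{\mathcal B}\int{}^*\mu(Y\cap q\mathcal B)\,d\nu(q)\le e^{-T\mathsf h}\rho^{-C_2}\sum_{\mathcal B}{}^*\mu(Y\cap W\mathcal B).
\]
Thus some $W\mathcal B$ meets $Y$ in measure at least $\eps\rho^{C_1+C_2}$. Choosing greedily, we find at most $\rho^{-C_3}$ sets $W\mathcal B$ whose union has measure at least $1-3\eps$.

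\emph{Step 2: an approximate equation.} Fix $x\in\mathcal B$ and write $c_{s^T,x}=f_1s^Tf_2$ with $f_1,f_2\in\mathcal K$. For $x'\in\mathcal B$ write $s^jx'=g_j\tau_{s^jx}(y_j)$, with $(g_j,y_j)$ $O(\delta)$-close to $(1,0)$.

Let $j<T$ be a multiple of $t$ with $y_j\in D$. Since $s^t$ is short, $s^l\tau_{s^jx}(y_j)$ stays infinitesimally close to $s^{j+l}x$ for $0\le l\le t$. By induction on $l$, the element $s^lg_js^{-l}$ then stays $O(\delta)$-close to $1$. Comparing coordinates gives $y_{j+t}=h(y_j)$ and $g_{j+t}=s^tg_jc(y_j)^{-1}$, where $(c,h)$ is the transition of $(s^t,s^jx)$. After $C$ such steps we obtain $g_T=s^Tg_0c_{s^T,x}(y_0)^{-1}$, that is,
\[
s^T\big(g_0f_2(y_0)^{-1}\big)s^{-T}=g_Tf_1(y_0).
\]
For $g$ near $1$ write $g=qw$ with $q\in Q$ and $w\in V^-$, and put $\varphi(g)=w_{i+1,i}$. This function is left $Q$-invariant and bounded near $1$, and $\varphi(sgs^{-1})=e^{-\alpha(b)}\varphi(g)$. Hence
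\[
|\varphi(gf_2(y)^{-1})|\le e^{C\alpha(b)}\qquad\text{whenever }g\tau_x(y)\in W\mathcal B .
\]

\emph{Step 3: an exact equation.} Truncating $\log f_2$, we see that the following internal statement holds for every $C\in\N$. There are at most $\rho^{-C_3}$ pairs $(x,p)$, where $p$ is a ${}^*\mf g$-valued polynomial whose coefficients of degree $j$ have size at most $\rho^{1/3-j}$, with this property: for the functions
\[
f(g\tau_x(y))=\varphi\big(g\exp(-p(y))\big)
\]
on the balls of radius $\rho^2$ about the points $x$, the sets $\{|f|_\infty\le\rho^{-C\alpha(b)/2}\}$ cover measure at least $1-3\eps$.

By overspill, the statement holds for some infinite $C$. The coefficient bounds make the resulting functions a $1$-system, and its zeros have measure at least $1-3\eps$. The estimate on $df$ holds because $g\exp(-p(y))\in G^{<1}$. Finally let $\eps\to0$.
\end{proof}

\begin{proposition}\label{tangent}
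For almost every $x\in\Omega$, the space $\mf w_x=\{\xi\in\mf g_K:\xi\cdot x\in T_xS_x\}$ equals $\mf q_K$.
\end{proposition}

\begin{proof}
Clearly $\mf q_K\subset\mf w_x$. Let $e_i-e_{i+1}$ be a simple root of $V$. By Lemmas \ref{unique} and \ref{equation}, almost surely every unit vector $\xi\in\mf w_x$ has $|\xi_{i+1,i}|<1$. By \eqref{equiv}, the same holds for $\Ad(p)\xi$, for all $p$ in a countable dense subset of $P$. The real span of the forms $\xi\mapsto(\Ad(p)\xi)_{i+1,i}$ contains every entry $\xi_{jl}$ with $j>i\ge l$. Letting $i$ vary, we see that $\mf w_x$ contains no unit vector of $\operatorname{Lie}V^-(K)$.
\end{proof}

\subsection{Holonomy of sheets along $V$}\label{cells}

Put $\eps_0=\mu(\Omega)/(10n^4)$. Choose an internal set $E\subset\Omega$ with $\mu(\Omega\setminus E)<\eps_0$, consisting of Pesin points that satisfy Proposition \ref{tangent}. By saturation, there are one $\ell$-system and an internal map $x\mapsto i(x)$ such that each $x\in E$ is a regular zero of $F_{i(x)}$.

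Consider the equation $F_{i(x)}(w\tau_x(y))=0$ with $w\in V^-(K)$. By Proposition \ref{tangent}, some non-zero maximal minor of its Jacobian involves all the $w$-variables. Take the largest such minor. By saturation, it is bounded below uniformly on $E$. The implicit function theorem gives a real $r>0$, independent of $x$, such that $S_x$ is swept out by local $Q(K)$-orbits through
\[
\sigma_x(z)=w_x(z)\tau_x(\iota_x(z)),\qquad z\in\B_r=\{z\in K^{d'}:\|z\|\le r\}.
\]
Here $d'=d+\dim V-\ell\le d$ and $\sigma_x(0)=x$. The map $w_x$ is analytic with values in $(V^-)^{<1}$. The map $\iota_x:\B_r\to D$ parametrizes the graph of an analytic map over a coordinate subspace. By Cramer's rule, $\iota_x$ is isometric once $r$ is small.

Partition $E$ internally into moderately many \emph{cells} on which $i(x)$ is constant, and choose a center in each. Take the cells so small that every point of a cell with center $x'$ is a point $q\sigma_{x'}(z)$ of the above parametrization, with $q\in Q^{<1}$ and $z\in\B_{r/2}$.

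Let $(c,h)$ be a transition from $x\in E$ to $x'\in E$ of one of two kinds:
\begin{itemize}
\item that of a tame pair $(q,x)$ with $q\in{}^*Q_0$ and $qS_x=S_{qx}$;
\item that of Lemma \ref{tame}(1) from $x$ to the center of its cell.
\end{itemize}
Then $h\circ\iota_x=\iota_{x'}\circ\hat h$ for an analytic isometric automorphism $\hat h$ of $\B_r$, and
\[
\hat c=(w_{x'}\circ\hat h)\,(c\circ\iota_x)\,w_x^{-1}
\]
takes values in $Q(K)$. Indeed, both assertions are analytic identities that hold near $0$, hence on $\B_r$, and the inverse transition gives the inverse of $\hat h$. We have $\hat c(z)\sigma_x(z)=\sigma_{x'}(\hat h(z))$, and these pairs compose as before. A subscript $L$ will denote the projection $Q\to L$.

\begin{proposition}\label{levi}
Let $\beta$ be a basic root and $u\in{}^*U^\beta$ moderate. There are at most $4n^2$ moderate elements $q_l\in{}^*Q_0$, including $1$ and $u$, with the following property. If $q_lx\in E$ and $q_lS_x=S_{q_lx}$ for all $l$, then $(u,x)$ is tame and $\|(\hat c_{u,x})_L^{\pm1}\|\le1$ on $\B_r$. The $q_l$ depend internally on $u$ in any internal set of moderate elements.
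\end{proposition}

\begin{proof}
We use finitely many factorizations, and the $q_l$ are their partial products. Let $b\in\mf b$ with $\beta(b)>0$. Scale $b$ so that $a=\exp(tb)$ satisfies $a^{-1}ua\in G^{<1}$. By Lemma \ref{tame}, the factorization $u=a\cdot(a^{-1}ua)\cdot a^{-1}$ shows that $(u,x)$ is tame.

We have $G^{<1}=Q^{<1}(V^-)^{<1}=(V^-)^{<1}Q^{<1}$ and $Q\cap V^-a=\{a\}$. Hence $Q(K)\cap G^{<1}aG^{<1}=Q^{<1}aQ^{<1}$, and likewise for $a^{-1}$. So every value $w$ of $(\hat c_{u,x})_L$ lies in $L^{<1}aL^{<1}a^{-1}L^{<1}$. By Gaussian elimination,
\begin{equation}\label{shape}
w\in L^{<1}(1+Y)L^{<1},
\end{equation}
where the matrix $Y$ is supported on the roots of $L$ that are positive on $b$. Since $\det w=1$, it is enough to show $\|w\|\le1$.

Suppose first that we are in Case I, or in Case II with $m\ge3$. Then no root $\gamma$ of $L$ is a positive multiple of $\beta$ on $\mf b$. So for each $\gamma$ we can use an element $b$ with $\beta(b)>0\ge\gamma(b)$. If $\|w\|>1$, then \eqref{shape} shows that a largest entry of $w$ sits at a root of $L$ that is positive on every $b$ used. This is impossible.

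Now suppose $m=2$. The group $U^\beta$ lies in an abelian plane of $V$, on which the block $\SL(2,\R)\le Q_0$ acts by its standard representation. Let $u_1=u,u_2,u_3$ be the conjugates of $u$ by the rotations of this block through $0$, $2\pi/3$ and $4\pi/3$. Then $u_3u_2u_1=1$. Composing transitions along this triangle gives $w_3w_2w_1=1$ with $w_1=w$. By \eqref{shape} and Lemma \ref{tame}(1),
\[
w_j\in L^{<1}(1+s_jN_j)L^{<1},\qquad s_j\in K,
\]
where the $N_j$ are real nilpotent matrices of the $2\times2$ block with distinct kernels.

After a cyclic permutation, the factors with $|s_j|>1$ are adjacent. Divide each of them by $s_j$ and reduce modulo the maximal ideal of $\mathcal O$. These factors become $N_j$, and the others become invertible matrices. A product of distinct $N_j$ is non-zero, so the reduced product is non-zero. Hence $\|w_1\|\|w_2\|\|w_3\|=1$, and all three norms equal $1$.
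\end{proof}

\section{A Bieberbach theorem for sheets}\label{bieb}

Fix one of the maps $\sigma=\sigma_x$ and a closed ball $\B\subset\B_r$, which we rescale to be the unit ball. Put
\[
\hat S=Q(K)\times\B,\qquad\pi:\hat S\to\mathbf M,\quad\pi(q,z)=q\sigma(z).
\]
The map $\pi$ is $Q(K)$-equivariant, and it is injective on every set $qQ^{<1}\times\B$.

Let $\mathcal G$ be the group of maps $\gamma(q,z)=(qc(z)^{-1},h(z))$, with $c:\B\to Q(K)$ and $h:\B\to\B$ analytic, such that
\[
[\gamma]:=\max(\|c_L-1\|,\|h-\mathrm{id}\|)<1 .
\]
There is no restriction on the $V$-part of $c$. The group of \emph{deck transformations} is $\Lambda=\{\gamma\in\mathcal G:\pi\circ\gamma=\pi\}$. For $0<\eps<1$ it has the subgroup $\Lambda_\eps=\{\gamma\in\Lambda:[\gamma]\le\eps\}$.

Fix a diagonal matrix $a$ over $K$ that centralizes $L$ and strictly contracts $\mf v_K$. Put
\[
\|\gamma\|_j=\max(\|a^jca^{-j}-1\|,\|h-\mathrm{id}\|).
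\]
Each $\gamma\in\mathcal G$ has $\|\gamma\|_j<1$ for all large $j$. Define $\|X\|_j$ in the same way for $Q(K)$-invariant analytic vector fields $X$ on $\hat S$. These norms are equivalent for different $j$.

An element $\gamma$ acts on analytic maps $\B\to K^n$ by an operator within $\|\gamma\|_j$ of the identity, for the norm $\|a^j\cdot\|$. Non-zero integers have absolute value one, so the usual series converge. Thus $\log$ is a norm preserving bijection from $\{\|\gamma\|_j<1\}$ onto $\{\|X\|_j<1\}$. With the appropriate sign for the bracket, the Campbell--Hausdorff formula holds. The norm of a commutator is at most the product of the norms.

\begin{proposition}\label{bieberbach}
Let $\Lambda'$ be a subgroup of $\Lambda$ and let $\mf n$ be the $k$-span of $\log\Lambda'$. Then $\mf n$ is a finite dimensional nilpotent Lie algebra over $k$, and:
\begin{enumerate}
\item for some $y\in\hat S$, the evaluation map $\mf n\otimes_kK\to T_y\hat S$ is injective;
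\item no non-zero element of $\mf n$ is everywhere tangent to the $V(K)$-orbits.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (1) bounds $\dim_k\mf n$ by $\dim\hat S$. So it suffices to treat a finitely generated group $\Lambda'=\langle\gamma_1,\dots,\gamma_p\rangle$. Choose $j$ with $\|\gamma_i\|_j\le\vartheta<1$ for all $i$.

\emph{Step 1: nilpotence.} An $l$-fold commutator in $\Lambda'$ has $j$-norm at most $\vartheta^l$. For large $l$ its $0$-norm is less than one, so it is trivial by the injectivity property of $\pi$. The logarithm of the iterated commutator of $\gamma_{i_1}^{s_1},\dots,\gamma_{i_l}^{s_l}$ is analytic in $s\in\mathcal O^l$ and vanishes on $\mathbb Z^l$. So its coefficient of $s_1\cdots s_l$, which is the corresponding Lie bracket, is zero.

Hence the $\log\gamma_i$ generate a finite dimensional nilpotent Lie algebra $\mf l$ over $\mathbb Q$. By Malcev's theory \cite[Chapter II]{Rag}, $\Lambda'$ is a cocompact lattice in the real Lie group $R=\exp(\mf l\otimes\R)$, and $\log\Lambda'$ lies between two lattices of $\mf l$. Every element of $\mf l_K=\mf l\otimes_{\mathbb Q}K$ defines a vector field, and $\mf n$ is the image of $\mf l_k=\mf l\otimes_{\mathbb Q}k$.

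\emph{Step 2: a nilmanifold in $\mathbf M$.} The finite elements of ${}^*R$ act on $\hat S$ through $\mathcal G$, with $j$-norm at most $\vartheta$. Every point of $Z={}^*(\Lambda'\backslash R)$ has a finite representative $g$, unique up to $\Lambda'$. So for $y\in\hat S$ we can define
\[
\Phi_y:Z\to\mathbf M,\qquad\Phi_y(\Lambda'g)=\pi(gy).
\]
We claim that if $X\in{}^*(\mf l\otimes\R)$ is moderate and $X(y)=\xi\cdot y$ with $\xi\in\mf v_K$, then
\begin{equation}\label{flow}
\Phi_y(\zeta\exp X)=\exp(\xi)\,\Phi_y(\zeta)\qquad\text{for all }\zeta\in Z.
\end{equation}
For finite $X$ this follows from $\exp(X)y=\exp(\xi)y$ and equivariance. It remains to pass from a finite $X$ to $JX$, where $J$ is a moderate positive hyperinteger.

Truncating power series on a fundamental domain, we approximate $\Phi_y$ within $\rho^C$ by an internal map, for any given $C$. Lift $\xi$ to ${}^*\mf v$. Since $\xi$ is nilpotent, \eqref{Cj} gives one moderate Lipschitz constant for all the maps $\exp(i\xi)$ with $0\le i\le J$. Summing the errors of $J$ steps gives \eqref{flow} for $JX$ up to $\rho^{C-C'}$, with $C'$ independent of $C$. This proves the claim.

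Now let $X\in\mf l_k$ define a field tangent to the $V(K)$-orbits. After multiplying by a moderate hyperinteger, we may assume $\exp X\in{}^*\Lambda'$. By \eqref{flow}, $\exp\xi$ fixes $\pi(y)$. So $\xi=0$ by \eqref{free}. As $y$ was arbitrary, this proves (2).

\emph{Step 3: stabilizers are rational.} We show that the subalgebra $\mf s_y=\{X\in\mf l_K:X(y)=0\}$ is defined over $k$. Let $X\in\mf s_y$ and let $C$ be large. The pigeonhole principle in $Z$ gives moderate hyperintegers $J_1\ne J_2$ and an element $Y$ of size at most $\rho^C$ such that
\[
\gamma=\exp(J_1X)\exp(Y)\exp(-J_2X)\in{}^*\Lambda' .
\]
Let $g$ be a finite representative of the coset of $\exp(J_1X)$. By \eqref{flow}, both $\pi(gy)$ and $\pi(g\exp(Y)y)$ equal $\pi(y)$. Since $C$ is large, $\|g\exp(Y)g^{-1}\|_0<1$. The injectivity property of $\pi$ gives $\exp(Y)y=y$. So $Y\in\mf s_y$, and hence $\log\gamma\in\mf s_y\cap\mf l_k$. Moreover
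\[
\frac{\log\gamma}{J_1-J_2}\equiv X+\frac{Y}{J_1-J_2}\pmod{[\mf s_y,\mf s_y]},\qquad|J_1-J_2|\ge1 .
\]
Letting $C\to\infty$, we see that the $K$-span of $\mf s_y\cap\mf l_k$ maps onto $\mf s_y/[\mf s_y,\mf s_y]$. This span is a subalgebra of the nilpotent algebra $\mf s_y$, so it equals $\mf s_y$.

\emph{Step 4: proof of (1).} Choose $y$ with $\dim\mf s_y$ minimal. Near $y$, the map $y'\mapsto\mf s_{y'}$ is analytic, with values in the $k$-points of a Grassmannian. The image of a non-constant analytic function contains a ball, and the proper subfield $k$ contains none. So this map is locally constant. The fields in $\mf s_y$ therefore vanish near $y$, hence everywhere. Since $\mf s_y$ is defined over $k$, we get $\mf n\otimes_kK=\mf l_K/\mf s_y$.
\end{proof}

By (1), we may regard $\mf n\otimes_kK$ as an algebra of vector fields. Let $\mf i\subset\mf n\otimes_kK$ be the ideal of fields everywhere tangent to the $V(K)$-orbits. Evaluation at a point $y$ maps $\mf i$ onto a subalgebra $\mf i(y)\subset\mf v_K$. By (1) again,
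\begin{equation}\label{dim}
\dim\mf i\le\dim V .
\end{equation}

\section{Proof of Theorem \ref{measure}}\label{galois}

For each cell we apply Section \ref{bieb} to the map $\sigma$ of its center and to $\B=\B_{r/2}$. Each point $x$ of the cell has a lift $\tilde x\in Q^{<1}\times\B$. The $k$-spans of the sets $\log\Lambda_\eps$ are finite dimensional, so they stabilize as $\eps\to0$. From now on $\mf n$ is this stable algebra and $\mf i$ is its ideal defined above. Both depend on the cell.

\subsection{Returns along $V$}

\begin{lemma}\label{onto}
For all $x$ in a subset of $E$ of positive measure, evaluation at $\tilde x$ is an isomorphism $\mf i\to\mf v_K$.
\end{lemma}

\begin{proof}
Fix a basic root $\beta$ and $C\in\N$, and put $u=\exp(\rho^{-C}X_\beta)$. Let $J$ be a moderate hyperinteger, to be chosen. For $1\le j\le J$, Proposition \ref{levi} attaches elements $q_l$ to $u^j$. Choose an internal set of measure less than $\eps_0$ containing the exceptional set of \eqref{equiv} for this whole family. Call $(j,x_0)$ \emph{admissible} if $x_0$ avoids this set and all the points $q_lx_0$ attached to $u^j$ lie in $E$.

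For admissible $(j,x_0)$, compose the transition of $(u^j,x_0)$ with the transition to the center of the cell of $u^jx_0$. By Section \ref{cells}, we obtain a map
\[
\theta_j(q,z)=(qc_j(z)^{-1},h_j(z))
\]
of $Q(K)\times\B_r$, which intertwines the projections to $\mathbf M$ defined by $\sigma_{x_0}$ and by that center. It sends $(u^j,0)$ to the lift of $u^jx_0$. The map $h_j$ is an isometry of $\B_r$ preserving $\B_{r/2}$, and $\|(c_j)_L^{\pm1}\|\le1$.

Label $(j,x_0)$ by the cell of $u^jx_0$ and by the Taylor coefficients of $((c_j)_L,h_j)$ at $0$ up to order $C'$, rounded to precision $\rho^{C'}$. These coefficients are computed from finitely many derivatives of the action and of the $F_i$, so the label is an internal function. By the Cauchy estimates, if $C'$ is large then equal labels for $(j,x_0)$ and $(j',x_0)$ imply
\[
\theta_{j'}\theta_j^{-1}\in\Lambda_{e^{-C}}\quad\text{over }\B_{r/2}.
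\]
The same estimates bound the number of labels by $\rho^{-C_1}$, with $C_1$ independent of $J$. Take $J\ge\rho^{-C_1-1}$.

Let $E_{\beta,C}$ be the internal set of points $u^jx_0$ such that $(j,x_0)$ is admissible and shares its label with an admissible $(j',x_0)$, $j'\ne j$. For each $x_0$, at most $\rho^{-C_1}$ admissible $j$ have $u^jx_0\notin E_{\beta,C}$. For each $j$, the set of $x_0$ with $u^jx_0\in E$ and $(j,x_0)$ not admissible has measure at most $(4n^2+2)\eps_0$. Averaging over $j$ gives $\mu(E\setminus E_{\beta,C})\le(4n^2+2)\eps_0$. By the choice of $\eps_0$, the set $\bigcap_\beta\limsup_CE_{\beta,C}$ has positive measure.

Let $x$ lie in this set and let $\beta$ be basic. For arbitrarily large $C$, we have found $\gamma=\theta_{j'}\theta_j^{-1}\in\Lambda_{e^{-C}}$ and $v=u^{j-j'}\in U^\beta(K)$ with
\[
\|v\|\ge e^C,\qquad\gamma\tilde x\in vQ^{<1}\times\B .
\]
For large $C$ we have $\log\gamma\in\mf n$. The projection of $\log\gamma$ to a vector field on $L(K)\times\B$ has norm at most $e^{-C}$. On the finite dimensional space $\mf n\otimes K$, this projection has kernel $\mf i$. So for large $C$ there is $Y\in\mf n\otimes K$ with the same projection and $\|Y\|_0<1$.

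Then $\gamma=\exp(Y)\exp(Y')$ with $Y'\in\mf i$. Put $V_x=\exp\mf i(\tilde x)$. We have $\exp(Y')\tilde x\in V_x\tilde x$, so $\gamma\tilde x\in V_xQ^{<1}\times\B$. Therefore $v\in V_xV^{<1}$.

The quotient map $V(K)\to V_x\backslash V(K)$ is a polynomial map to an affine space. It is bounded on an unbounded subset of $U^\beta(K)$, so it is constant on $U^\beta(K)$. Hence $V_x$ contains all basic root groups, and $\mf i(\tilde x)=\mf v_K$. Injectivity follows from \eqref{dim}.
\end{proof}

\subsection{Galois conjugates}

Extend scalars to an algebraic closure $\bar K$ of $K$. Each $\varsigma\in\operatorname{Aut}(\bar K/k)$ acts on $\mf n\otimes_k\bar K$ and carries $\mf i$ to an ideal $\mf i^\varsigma$ of the same dimension.

\begin{lemma}\label{Uinv}
There is a point $x$ as in Lemma \ref{onto} such that, for every $\varsigma$, the subspace $(\mf i\cap\mf i^\varsigma)(\tilde x)$ of $\mf v_{\bar K}$ is $\Ad(U)$-invariant.
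\end{lemma}

\begin{proof}
Let $\beta$ be any positive root and $C\in\N$. Cut the cells into moderately many pieces of diameter at most $\rho^C$. Under $\exp(\rho^{-C}X_\beta)$, the points of one piece that do not return to it within $J$ steps have measure at most $1/J$. Take $J$ moderate and large, and use \eqref{equiv}. Then for almost every $x\in E$ there is a moderate $u\in{}^*U^\beta$ such that $x'=ux$ lies in the cell of $x$ and
\[
\|u\|\ge e^C,\qquad|\operatorname{dist}(x,x')|\le e^{-C},\qquad uS_x=S_{x'} .
\]
Choose $x$ as in Lemma \ref{onto} with this property for all $\beta$ and $C$.

Since $uS_x=S_{x'}$, there is a $Q(K)$-equivariant analytic isomorphism $\theta$ between invariant open subsets of $\hat S$, with $\pi\circ\theta=\pi$ and $\theta(u\tilde x)=\tilde x'$. We have no bound on its distortion and need none. Let $\B'$ be a small closed ball about the base point of $\tilde x'$. Let $\mf n'$ and $\mf i'$ be given by Section \ref{bieb} for the full deck group over $\B'$.

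For $\eps$ small enough, depending on $\theta$ and $\B'$, restriction and conjugation by $\theta$ both send $\Lambda_\eps$ into this deck group. So restriction and $\theta_*$ are injective $k$-linear maps $\mf n\to\mf n'$. Both send $\mf i$ into $\mf i'$, hence onto $\mf i'$ by Lemma \ref{onto} and \eqref{dim}. Being defined over $k$, both send $\mf j=\mf i\cap\mf i^\varsigma$ onto $\mf i'\cap(\mf i')^\varsigma$. Evaluating at $\tilde x'$ gives
\[
\mf j(\tilde x')=\mf j(u\tilde x)=\Ad(u)\,\mf j(\tilde x).
\]
Let $C\to\infty$. The left side tends to $\mf j(\tilde x)$ in the Grassmannian. The right side tends to the limit at infinity of a $U^\beta$-orbit, which is a $U^\beta$-fixed point. So $\mf j(\tilde x)$ is $U^\beta$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
We work in the cell of the point $x$ of Lemma \ref{Uinv}. The intersection of all the $\mf i^\varsigma$ is defined over $k$, so it is zero by Proposition \ref{bieberbach}(2).

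Every non-zero $\Ad(U)$-invariant subspace of $\mf{sl}_n$ contains the elementary matrix $E_{1n}$. If all the spaces $\mf i\cap\mf i^\varsigma$ were non-zero, they would therefore all contain the element of $\mf i$ with value $E_{1n}$ at $\tilde x$. So $\mf i\cap\mf i^\varsigma=0$ for some $\varsigma$. These two ideals then commute.

Take $y$ as in Proposition \ref{bieberbach}(1), so that $\mf i(y)=\mf v_{\bar K}$. Suppose that $X\in\mf i^\varsigma$ is tangent at $y$ to the $Q$-orbit, say $X(y)=\xi\cdot y$. Since $X$ commutes with $\mf i$, the element $\xi\in\mf q_{\bar K}$ centralizes $\mf v$. The centralizer of $\mf v$ in $\mf q$ lies in $\mf v$, so $\xi\in\mf i(y)$. Evaluation at $y$ is injective, so $X\in\mf i\cap\mf i^\varsigma=0$.

Thus $\mf i^\varsigma$ embeds in the tangent space of $\B$ over $\bar K$, and
\[
d\ge d'\ge\dim\mf i^\varsigma=\dim V\ge n-1 .
\]
This contradicts $d\le n-2$, so Assumption \ref{ass} is impossible. Finally, $P$ is amenable, so $P$-invariant probability measures exist.
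\end{proof}

\section{Proof of Theorem \ref{main}}\label{class}

In this section all objects and norms are the usual real ones. A representation or linear cocycle of $G$ is \emph{subexponential} if, for every $\eps>0$, each $g$ acts with norm at most $C_\eps\|g\|^\eps$.

\subsection{Transverse growth}

\begin{proposition}\label{subexp}
The cocycle $D^\perp$ is subexponential.
\end{proposition}

\begin{proof}
Suppose not. By the Cartan decomposition, $\sup_M\|D^\perp a^j\|$ grows exponentially for some $a\in A$. So some $a$-invariant probability measure $\mu$ has
\[
\lambda_+(a,\mu)=\inf_j\frac1j\int\log\|D^\perp a^j\|\,d\mu>0 .
\]
This quantity is affine and upper semicontinuous in $\mu$, and it is unchanged when $\mu$ is translated by the centralizer of $a$. So it stays positive when we average $\mu$ along a F\o lner sequence of an abelian group centralizing $a$.

Call a connected subgroup $U'\le U$, normal in $P$, \emph{bad} if some $A$-ergodic $AU'$-invariant measure has a non-zero transverse exponent. Averaging over $A$ shows that the trivial group is bad. Let $U'$ be a maximal bad group and $\mu$ a corresponding measure. We claim that $\mu$ is $G$-invariant. If $U'=U$, this is Theorem \ref{measure}.

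Otherwise let $\beta=e_i-e_j$ be maximal among the positive roots outside $U'$. If $\lambda_+(a,\mu)>0$ for some $a\in\ker\beta$, then averaging over $U^\beta$ and then over $A$ shows that $U'U^\beta$ is bad. So all transverse exponents of $\mu$ are multiples of $\beta$. In particular $\beta$ is unique, and the positive roots outside $U'$ are those of the block $\{i,\dots,j\}$.

If $j>i+1$, some signed permutation of this block normalizes $AU'$ and moves the line $\R\beta$. The translate of $\mu$ then contradicts what we just proved. So $\beta$ is simple. Choose $a\in\ker\beta$ positive on all roots of $U'$. By Section \ref{entropy}, the equality $h_\mu(a)=h_\mu(a^{-1})$ forces $\delta_{-\gamma}=1$ for every root $\gamma$ of $U'$. The group $U'$ and its transpose generate $G$, which proves the claim.

The non-zero space $\mf a_0(\mu)$ is now invariant under the whole Weyl group, so it equals $\mf a$. This contradicts the choice of $\mu$.
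\end{proof}

\subsection{An invariant transverse distribution and metric}

\begin{lemma}
There is a continuous $G$-invariant subbundle $\mathcal E\subset TM$ complementary to the orbits.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the Banach space of continuous $1$-forms that take a constant value on each vector field of $\mf g$. It maps equivariantly onto $\mf g^*$, and the kernel is subexponential by Proposition \ref{subexp}.

For $a\in A$ let $\mathcal C_a$ consist of the forms that tend to zero exponentially under $a^{-j}$, $j\to\infty$. The spectrum of $a$ on the kernel lies on the unit circle. By the Riesz decomposition, $\mathcal C_a$ maps isomorphically onto the corresponding subspace of $\mf g^*$. It is invariant under every $g$ for which $a^{-j}ga^j$ stays bounded.

Take $a$ regular and dominant, and let $\omega\in\mathcal C_a$ lift a highest weight vector, of weight $\chi$. Then $\omega$ is $U$-invariant and has weight $\chi$. So it lies in $\mathcal C_{a'}$ for every dominant $a'\ne1$. For a simple root $\alpha$, we can choose such an $a'$ in $\ker\alpha$, because $n\ge3$. It follows that $X_{-\alpha}^{\chi(\alpha^\vee)+1}\omega=0$.

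These relations present the irreducible module of highest weight $\chi$ \cite[\S21.4]{Hum}. So, among forms with distribution coefficients, $\omega$ generates a $\mf g$-module isomorphic to $\mf g^*$. Being finite dimensional, this module is $G$-invariant. It is then spanned by translates of $\omega$, so it lies in $\mathcal C$. Let $\mathcal E$ be the common kernel of its elements.
\end{proof}

We use strong property (T) in the following form \cite{Laf,dLdlS}; see \cite[Section 6]{BFH}. There are probability measures $m_j$ on $G$, supported in $\{\|g\|\le e^{Cj}\}$, with this property. In every continuous subexponential representation on a space isomorphic to an $L^p$ space, $1<p<\infty$, the operators $m_j$ converge exponentially fast to a projection onto the invariant vectors.

\begin{lemma}
The bundle $\mathcal N$ has a H\"older continuous $G$-invariant metric.
\end{lemma}

\begin{proof}
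Let $\mathcal J$ be the bundle of $1$-jets along $\mathcal E$ of sections of $S^2\mathcal N^*$. It is a continuous $G$-bundle, and an extension of $S^2\mathcal N^*$ by $\mathcal E^*\otimes S^2\mathcal N^*$. Since $\mathcal E\cong\mathcal N$, it is subexponential. So is the Jacobian of the action, as $G$ is unimodular. Thus strong property (T) applies to $L^p(M,\mathcal J)$. Fix $p>\dim M$.

Let $\mathsf g$ be a smooth metric on $\mathcal N$ and $\psi$ a smooth compactly supported probability density on $G$. Put $\mathsf g_j=\psi*m_j*\mathsf g$. These metrics and their derivatives along $\mathcal E$ converge exponentially fast in $L^p$. So do their derivatives along the orbits, which fall on $\psi$. By the Sobolev embedding theorem, $\mathsf g_j$ converges exponentially fast in a H\"older norm, and the limit is invariant.

For a unit vector $v$, Proposition \ref{subexp} gives $\mathsf g_j(v,v)\ge C_\eps^{-1}e^{-\eps j}$ for every $\eps>0$. Since the convergence is exponential, the limit cannot vanish on $v$.
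\end{proof}

\subsection{Construction of the lattice}

\begin{proof}[Proof of Theorem \ref{main}]
By the two lemmas, the derivatives $Dg|_{\mathcal E}$ are bounded uniformly in $g$. Consider the $G$-invariant distance
\[
d_\infty(x,y)=\sup_{g\in G}\operatorname{dist}(gx,gy).
\]
By Peano's theorem, a segment in a local transversal lifts to a curve through $x$ tangent to $\mathcal E$. So every plaque near $x$ contains a point $y$ with $d_\infty(x,y)$ at most a constant times the distance from $x$ to the plaque. Two points $y$ and $hy$ of one plaque cannot be $d_\infty$-close unless $h=1$. Indeed, since $G$ is connected, all conjugates of $h$ would then be close to $1$.

Thus $d_\infty$-balls of a uniform size project homeomorphically onto open subsets of local transversals. These charts make $(M,d_\infty)$ a smooth $d$-manifold, with uncountably many components and a complete H\"older Riemannian metric. Each element of $G$ acts on it isometrically.

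Let $N$ be a component and $\Delta\le G$ its stabilizer. The map $G\times N\to M$ is a local homeomorphism, injective on sets of uniform size. Its images for different components are open, and are equal or disjoint, so it is onto. Hence
\[
M=(G\times N)/\Delta,
\]
where $\gamma\in\Delta$ acts by $(g,y)\mapsto(g\gamma^{-1},\gamma y)$. This action is free, properly discontinuous and cocompact.

Isometries of $N$ are $C^1$ \cite{Tay}. So the closure $H$ of the image of $\Delta$ in $\operatorname{Isom}(N)$ is a Lie group \cite[Chapter V]{MZ}. It acts properly on $N$, and
\[
\dim H\le d(d+1)/2<n^2-1 .
\]
The group $\Delta$ is a cocompact lattice in $G\times H$, and it projects injectively to $G$.

We claim that the identity component $H^0$ is trivial. The group $\Delta_0=\Delta\cap(G\times H^0)$ is a cocompact lattice in $G\times H^0$ with dense projection to $H^0$. Let $R$ be the largest connected amenable normal subgroup of $H^0$. By Auslander's theorem and Borel density \cite[Chapters V and VIII]{Rag}, the image of $\Delta_0$ in $G\times H^0/R$ is discrete. So $\Delta_0\cap R$ is cocompact in $R$. This intersection is trivial, so $R$ is compact.

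Suppose $H^0/R\ne1$. By density, some simple factor of $H^0/R$ lies in the same irreducible component of the lattice as $G$. By Margulis' arithmeticity theorem \cite{Mar}, that factor has the absolute type of $G$, hence dimension at least $n^2-1$. This is impossible, so $H^0$ is compact. Now $\Delta_0$ is a lattice in $G$ with dense image in $H^0$. By superrigidity \cite{Mar}, $H^0$ is locally a product of copies of $\operatorname{SU}(n)$. The dimension bound gives $H^0=1$.

So $H$ is discrete, and $\Gamma=\ker(\Delta\to H)$ is a cocompact lattice in $G$ that fixes $N$ pointwise. A lattice has finite index in its normalizer, so $\Delta/\Gamma$ is finite. Therefore $N$ is compact and $G/\Gamma\times N\to M$ is a finite equivariant covering.

It remains to check smoothness. Near $x\in N$, write $N$ as $\{w(y)\tau_x(y)\}$, with $w$ continuous and $w(0)=1$. For $\gamma\in\Gamma$, the element $w(y)^{-1}\gamma w(y)$ is the unique element near $\gamma$ that carries $\tau_x(y)$ into the image of $\tau_x$. So it depends smoothly on $y$. By Borel density, the map $g\mapsto(g^{-1}\gamma_ig)_i$ is an immersion when the $\gamma_i$ generate $\Gamma$. Hence $w$ is smooth.
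\end{proof}

\section{Some consequences for parabolic subgroups and foliations}

The first consequence extends a statement made in \cite{AS} for codimension one.

\begin{corollary}
A proper parabolic subgroup $Q$ of $\SL(n,\R)$, $n\ge3$, has no smooth locally free action on a closed manifold with orbits of codimension at most $n-2$.
\end{corollary}

\begin{proof}
The induced $G$-action is locally free, has the same codimension, and maps equivariantly onto $G/Q$. The space $G/Q$ has no invariant probability measure, which contradicts Theorem \ref{measure}.
\end{proof}

\begin{corollary}
Let $\mathcal F$ be a smooth foliation of a closed manifold, of codimension at most $n-2$, where $n\ge3$. Suppose that, for some smooth leafwise metric, every leaf is locally isometric to $X=\SL(n,\R)/\SO(n)$. Then every leaf of $\mathcal F$ is compact.
\end{corollary}

\begin{proof}
The local isometries from $X$ onto leaves form a smooth principal bundle over the manifold. Its structure group is the compact stabilizer of a point in $\operatorname{Isom}(X)$. The group $G$ acts on this bundle smoothly and locally freely, by precomposition. Its orbits have the codimension of $\mathcal F$ and project onto the leaves. Apply Theorem \ref{main} to each component of the bundle.
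\end{proof}

\end{document}
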